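\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathcal E}
\newcommand{\RR}{\mathcal R}
\newcommand{\PP}{\mathcal P}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The liquid crystal flow on planar domains]{The liquid crystal flow for the Oseen--Frank model on arbitrary planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

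\begin{abstract}
Hong and Xin constructed global solutions of the Oseen--Frank gradient flow, and of the associated Ericksen--Leslie system, on the whole plane. We first solve the Dirichlet problem for both systems on every open subset of $\R^2$, for all positive Frank constants and all data of finite energy. No regularity of the boundary or of the boundary values is assumed. There are finitely many singular times, and each costs at least the least energy of a nonconstant entire equilibrium. We then consider smooth domains and equal Frank constants, where the gradient flow is the harmonic map flow, and prove that it never develops a singularity on the boundary.
\end{abstract}

\subjclass[2020]{35K51, 35Q35, 58E20, 76A15}
\keywords{Liquid crystal flow, Navier--Stokes equations, Dirichlet problem, boundary regularity}
\maketitle

\section{Introduction}

The local orientation of a nematic liquid crystal is described by a unit vector field, the director, whose values are usually prescribed on the walls of the container. For the static problem, Hardt, Kinderlehrer and Lin \cite{HKL} proved existence and partial regularity of minimizers of the Oseen--Frank energy. Dai, Fu, Wang and Wang \cite{DFWW} recently showed that minimizers with smooth boundary data are smooth near the boundary. This paper concerns the corresponding questions for the evolution in two dimensions.

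Let $\Omega\subset\R^2$ be open, and regard a map $u:\Omega\to S^2$ as a vector field independent of $x_3$. Given $k_1,k_2,k_3>0$, put $k=\min\{k_1,k_2,k_3\}$. Up to a null Lagrangian, the Oseen--Frank energy is $E(u)=\int_\Omega W(u,\nabla u)\,dx$, where
\begin{equation}\label{W}
W=k|\nabla u|^2+(k_1-k)(\dv u)^2+(k_2-k)(u\cdot\curl u)^2+(k_3-k)|u\times\curl u|^2 .
\end{equation}
With $\Pi_u=I-u\otimes u$ and summation over repeated indices, the liquid crystal flow is
\begin{equation}\label{GF}
u_t=h(u):=\Pi_u\big(\p_\alpha[W_{p_\alpha}(u,\nabla u)]-W_u(u,\nabla u)\big).
\end{equation}

If $k_1=k_2=k_3$, then \eqref{GF} is the harmonic map flow. Struwe \cite{St} constructed global solutions of that flow with finitely many singular points on closed surfaces, and Chang \cite{C} did so for smooth boundaries and regular boundary values. Hong and Xin \cite[Theorem A]{HX} treated arbitrary Frank constants on $\Omega=\R^2$.

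Our first result removes every restriction on the domain. It also identifies the concentration constant of \cite{HX} as
\[
\e_*=\inf\Big\{\int_{\R^2}W(w,\nabla w)\,dx:\ w\in C^\infty(\R^2;S^2)\text{ is nonconstant},\ h(w)=0\Big\},
\]
which is positive by Lemma \ref{liou}. We write $\Omega(x,r)=\Omega\cap B_r(x)$. By the \emph{smooth case} we mean that $\Omega$ is bounded, and that $\p\Omega$ and the trace of the initial director are $C^\infty$.

\begin{main}\label{A}
Let $\Omega\subset\R^2$ be any open set, and let $u_0:\Omega\to S^2$ satisfy $\nabla u_0\in L^2(\Omega)$. Then \eqref{GF} has a global weak solution with $u(0)=u_0$ such that, for all $t\ge0$,
\[
u(t)-u_0\in H^1_0(\Omega),\qquad E(u(t))+\int_0^t\!\!\int_\Omega|u_t|^2\le E(u_0).
\]
It is smooth in $\Omega\times(0,\infty)$ outside a set of at most $E(u_0)/\e_*$ points. A point $(x,T)\in\Omega\times(0,\infty)$ is singular if and only if
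\begin{equation}\label{conc}
\limsup_{t\uparrow T}\int_{\Omega(x,R)}W(u(t),\nabla u(t))\ge\e_*\qquad\text{for all }R>0 .
\end{equation}
In the smooth case the last two assertions hold on $\overline\Omega\times(0,\infty)$.
\end{main}

We next couple \eqref{GF} to a fluid with velocity $v$ and pressure $P$. For constants $\nu,\lambda>0$, the Ericksen--Leslie system considered in \cite{HX} is
\begin{align}
v_t+v\cdot\nabla v-\nu\Delta v+\nabla P&=-\lambda\dv S(u),\qquad \dv v=0,\label{NS}\\
u_t+v\cdot\nabla u&=h(u),\label{dir}
\end{align}
where $S_{\alpha\beta}=\p_\alpha u\cdot W_{p_\beta}$ and $(\dv S)_\alpha=\p_\beta S_{\alpha\beta}$. The initial and boundary conditions are
\begin{equation}\label{data}
(u,v)=(u_0,v_0)\ \text{ at }t=0,\qquad (u,v)=(u_0,0)\ \text{ on }\p\Omega\times(0,\infty).
\end{equation}

For equal constants, global solutions with finitely many singular times were obtained by Hong \cite{Ho} on $\R^2$, and by Lin, Lin and Wang \cite{LLW} on smooth bounded domains with regular boundary values. Hong and Xin posed problem \eqref{NS}--\eqref{data} for general constants and solved it on $\R^2$ \cite[Theorem B]{HX}. Later work on $\R^2$ added the Leslie stress \cite{HLW,WW} and established uniqueness \cite{LTX}. We solve the problem on every planar open set.

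Let $L^2_\sigma$ and $H^1_{0,\sigma}$ be the closures in $L^2(\Omega)$ and $H^1(\Omega)$ of the space $\mathcal V(\Omega)$ of divergence-free fields in $C_c^\infty(\Omega;\R^2)$. Put
\[
\E(t)=E(u(t))+\frac1{2\lambda}\|v(t)\|_2^2,\qquad D(t)=\|h(u(t))\|_2^2+\frac\nu\lambda\|\nabla v(t)\|_2^2 .
\]
A \emph{weak solution} is a pair with $|u|=1$ and bounded energy which takes the given initial values and has the following properties.
\begin{itemize}
\item $u-u_0$ is continuous in time with values in $L^2$, and lies in $H^1_0$ at each time.
\item $v$ is weakly continuous with values in $L^2_\sigma$, and $v\in L^2(0,t;H^1_{0,\sigma})$ for finite $t$.
\item The equations hold in distributions, with divergence-free test fields in \eqref{NS}.
\end{itemize}
For \eqref{GF} we set $v=0$ and omit \eqref{NS}. As in the interior theory of the Navier--Stokes equations \cite{Se}, a point is \emph{regular} for \eqref{NS}--\eqref{dir} if $u$, $v$ and all their spatial derivatives are continuous in a space-time neighbourhood of it.

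\begin{main}\label{B}
Let $\Omega$ and $u_0$ be as in Theorem \ref{A}, and let $v_0\in L^2_\sigma$. Then \eqref{NS}--\eqref{data} has a global weak solution for which there are times $0<T_1<\dots<T_L$, with $0\le L\le\E(0)/\e_*$, such that
\begin{equation}\label{EI}
\E(t)+\int_0^tD\,ds+\e_*\,\#\{l:T_l\le t\}\le\E(0)\qquad\text{for all }t\ge0 .
\end{equation}
The solution is regular in $\Omega\times((0,\infty)\setminus\{T_l\}_{l=1}^L)$. A point $(x,T_l)$ with $x\in\Omega$ is singular if and only if \eqref{conc} holds there. In the smooth case, $(u,v)$ is $C^\infty$ on $\overline\Omega\times((0,\infty)\setminus\{T_l\}_{l=1}^L)$.
\end{main}

For equal constants $\e_*=8\pi k$, and the solutions of D\'avila, del Pino and Wei \cite{DPW} show that this constant in \eqref{conc} cannot be increased. Their solutions blow up at any prescribed interior points. Chang's theorem, like Theorem \ref{A}, also allows singular points on the boundary. We show that these do not occur.

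\begin{main}\label{C}
In the smooth case, if $k_1=k_2=k_3$, the solution in Theorem \ref{A} is smooth in a neighbourhood of $\p\Omega\times(0,\infty)$ in $\overline\Omega\times(0,\infty)$.
\end{main}

Lemaire's theorem \cite{Le} excludes bubbles defined on a half-plane. It does not exclude a bubble that approaches the boundary while shrinking even faster, and we know of no earlier result that does. We have not proved Theorem \ref{C} for unequal constants or in the presence of the fluid. We also make no claim of uniqueness on rough domains.

The construction in \cite{HX} rests on a local energy inequality, and hence on estimates of the pressure which are unavailable near a rough boundary. We avoid that inequality. We solve the exact system on smooth subdomains, and stop at the first time at which the sequence of solutions concentrates energy $\e_*$ anywhere. Equicontinuity in the weak topology shows that the limit loses this energy, so the stopping time is positive. We then restart, as in \cite{St}.

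For Theorem \ref{C} we bound the force with which the rest of the map can push a group of bubbles towards the wall. The bound shows that halving their distance $\rho$ from the boundary takes an amount of time or of dissipation of order at least $1/|\log\rho|$. These amounts are not summable over dyadic values of $\rho$.

Section 2 contains the elliptic estimates, and Section 3 the local theory on smooth domains. Theorems \ref{A} and \ref{B} are proved in Section 4, and Theorem \ref{C} in Section 5. The regularity statement used throughout is proved in Section 6.

\section{Estimates below the energy of a bubble}

Write $W(u,p)=p_\alpha\cdot A^{\alpha\beta}(u)p_\beta$ with $(A^{\alpha\beta})^T=A^{\beta\alpha}$. For $|u|=1$ we have $k|p|^2\le W\le C|p|^2$. Since $u\cdot\p_{\alpha\beta}u=-\p_\alpha u\cdot\p_\beta u$,
\begin{equation}\label{ell}
h(u)=a^{\alpha\beta}(u)\p_{\alpha\beta}u+B(u,\nabla u),\qquad a^{\alpha\beta}=2\Pi_uA^{\alpha\beta}\Pi_u+\delta^{\alpha\beta}u\otimes u,
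\end{equation}
where $B$ is polynomial in $u$ and a quadratic form in $\nabla u$. The coefficients are uniformly elliptic, because
\[
p_\alpha\cdot a^{\alpha\beta}p_\beta=2W(u,\Pi_up)+\sum_\alpha(u\cdot p_\alpha)^2\ge c|p|^2 .
\]
The chain rule also gives
\begin{equation}\label{stress}
\p_\beta S_{\alpha\beta}=\p_\alpha[W(u,\nabla u)]+h(u)\cdot\p_\alpha u .
\end{equation}

We use two settings in this section. In the \emph{interior setting}, $B_{2r}(x)\subset\Omega$, the constants do not depend on $\Omega$, and $\iota=0$. In the \emph{boundary setting}, $\Omega$ is smooth and bounded, $x\in\overline\Omega$, and $u=g$ on $\p\Omega\cap B_{2r}(x)$ for a fixed $g\in C^\infty(\overline\Omega;\R^3)$. The constants may then depend on $\Omega$ and $g$, and $\iota=1$.

The first lemma is a local form of estimates in \cite{St} and \cite[Lemma 3]{HX}.

\begin{lemma}\label{small}
There are $\e_1,r_0,C>0$, with $r_0=\infty$ in the interior setting, with the following property. If $r<r_0$, $u\in H^2(\Omega(x,2r);S^2)$ and $\int_{\Omega(x,2r)}|\nabla u|^2\le\e_1$, then
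\[
\int_{\Omega(x,r)}|\nabla^2u|^2\le C\int_{\Omega(x,2r)}\Big(|h(u)|^2+\frac{|\nabla u|^2+\iota}{r^2}\Big).
\]
\end{lemma}

\begin{proof}
Let $\phi\in C_c^\infty(B_{2r}(x);[0,1])$ equal $1$ on $B_r(x)$, with $|\nabla\phi|\le C/r$. By \eqref{ell},
\[
\p_\alpha(a^{\alpha\beta}(u)\p_\beta u)=h(u)+O(|\nabla u|^2).
\]
In the interior setting, multiply by $\p_\gamma(\phi^2\p_\gamma u)$ and integrate by parts twice. Ellipticity and Young's inequality give
\begin{equation}\label{cacc}
\int\phi^2|\nabla^2u|^2\le C\int\phi^2|\nabla u|^4+C\int_{\Omega(x,2r)}\Big(|h(u)|^2+\frac{|\nabla u|^2+\iota}{r^2}\Big).
\end{equation}
In the boundary setting, flatten the boundary and multiply by $\p_1(\phi^2\p_1(u-g))$, where $\p_1$ is tangential. This controls $\nabla\p_1u$. The equation then controls $\p_{22}u$, whose coefficient is invertible. So \eqref{cacc} holds again.

The embedding $W^{1,1}\subset L^2$, applied to $\phi|\nabla u|^2$, gives
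\[
\int\phi^2|\nabla u|^4\le C\e_1\int\big(\phi^2|\nabla^2u|^2+|\nabla\phi|^2|\nabla u|^2\big).
\]
The lemma follows for small $\e_1$.
\end{proof}

\begin{lemma}\label{liou}
We have $\e_*>0$. Moreover, a smooth finite-energy solution of $h(w)=0$ on a closed half-plane which is constant on the boundary is constant.
\end{lemma}

\begin{proof}
If an entire solution has $\int|\nabla w|^2\le\e_1$, Lemma \ref{small} with $r\to\infty$ gives $\nabla^2w=0$, so $w$ is constant. Thus $\e_*\ge k\e_1$.

For the half-plane $\{x_2\ge0\}$ we adapt the argument of \cite{Le}. By \eqref{stress}, the integrable vector field $(S_{21},S_{22}-W)$ is divergence free. On the boundary $\p_1w=0$, so $S_{22}-W=W$ there. Testing with a cut-off at radius $R\to\infty$ gives $\int_{\{x_2=0\}}W\,dx_1=0$. Hence $\nabla w=0$ on the boundary. Since $a^{22}$ is invertible, the equation shows inductively that all derivatives of $w$ vanish there.

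Smooth solutions of analytic strongly elliptic systems with analytic Dirichlet data are analytic up to a flat boundary \cite{M}. Therefore $w$ is constant.
\end{proof}

A blow-up argument of the usual kind now raises the threshold in Lemma \ref{small} to $\e_*$. In particular, the new threshold does not depend on the domain.

\begin{lemma}\label{H2}
Let $\e<\e_*$ and $r>0$. In either setting there is a constant $C$ such that every $u\in H^2(\Omega(x,2r);S^2)$ with $\int_{\Omega(x,2r)}W(u,\nabla u)\le\e$ satisfies
\[
\int_{\Omega(x,r)}|\nabla^2u|^2\le C\int_{\Omega(x,2r)}\big(|h(u)|^2+|\nabla u|^2+\iota\big).
\]
\end{lemma}

\begin{proof}
Write $\|h\|$ for the $L^2$-norm of $h(u)$ on $\Omega(x,2r)$. We claim that there is $\delta\in(0,\frac12\min\{r,r_0\})$, independent of $u$ and $x$, such that $\varrho=\delta/(1+\|h\|)$ satisfies
\[
\int_{\Omega(y,2\varrho)}|\nabla u|^2\le\e_1\qquad\text{for all }y\in\Omega(x,r).
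\]
The lemma follows from the claim by summing Lemma \ref{small} over a cover by discs of radius $\varrho$ whose doubles have bounded overlap, and using $\int|\nabla u|^2\le\e/k$.

Suppose the claim fails for $u_n$, $x_n$ and $\delta_n\to0$. Consider the discs $B_s(y)\subset B_{2r}(x_n)$ with $y\in\overline\Omega$ and $\int_{\Omega(y,s)}|\nabla u_n|^2\ge\e_1$. Choose one, $B_{s_n}(y_n)$, which minimizes $s/\dist(y,\p B_{2r}(x_n))$, and put $d_n=\dist(y_n,\p B_{2r}(x_n))$. Then
\[
s_n/d_n\le2\varrho_n/r\to0,\qquad s_n(1+\|h(u_n)\|)\le4\delta_n\to0 .
\]
By minimality, $\int_{\Omega(y,s_n/2)}|\nabla u_n|^2<\e_1$ whenever $y\in\overline\Omega$ and $|y-y_n|\le d_n/3$.

Lemma \ref{small} therefore bounds $u_n(y_n+s_n\,\cdot)$ locally in $H^2$, up to the rescaled boundary. A subsequence converges locally uniformly and locally in $H^1$ to a solution of $h(w)=0$. It is defined either on $\R^2$, or on a half-plane with constant boundary values, and it is smooth by Proposition \ref{reg}. Its Dirichlet energy in $B_1$ is at least $\e_1$, while $\int W(w,\nabla w)\le\e<\e_*$. This contradicts the definition of $\e_*$ in the first case, and Lemma \ref{liou} in the second.
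\end{proof}

\section{Local existence on smooth domains}

In this section and the next, every statement about \eqref{NS}--\eqref{dir} applies also to \eqref{GF}, on setting $v=0$ and omitting \eqref{NS}. The linear estimates that we use are recalled in Section 6.

\begin{theorem}[Local existence]\label{loc}
Let $\Omega$ be smooth and bounded, and let $u_0\in C^\infty(\overline\Omega;S^2)$. Let $v_0\in C^\infty(\overline\Omega;\R^2)$ be divergence free and vanish on $\p\Omega$. Then there is $T\in(0,\infty]$ such that \eqref{NS}--\eqref{data} has a solution which belongs to $W^{2,1}_5(\Omega\times(0,t))$ for all $t<T$ and is smooth on $\overline\Omega\times(0,T)$. It satisfies
\begin{equation}\label{EE}
\E(t)+\int_0^tD\,ds=\E(0),\qquad 0\le t<T .
\end{equation}
If $T<\infty$, then
\begin{equation}\label{blow}
\limsup_{t\uparrow T}\ \sup_{x}\int_{\Omega(x,r)}W(u(t),\nabla u(t))\ge\e_*\qquad\text{for every }r>0 .
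\end{equation}
\end{theorem}

\begin{proof}
We first let $u$ take values in $\R^3\setminus\{0\}$, put $\hat u=u/|u|$, and replace \eqref{dir} by
\begin{equation}\label{ext}
u_t+v\cdot\nabla u=|u|\,h(\hat u)+\hat u\,\Delta|u| .
\end{equation}
The right-hand side is $a^{\alpha\beta}(\hat u)\p_{\alpha\beta}u$ plus a smooth function of $(u,\nabla u)$.

Freeze the coefficients of the second derivatives in \eqref{ext} and \eqref{NS} at their initial values. The resulting linear system is triangular: one solves a parabolic system for $u$, and then the Stokes system for $v$. It thus has maximal regularity in $W^{2,1}_5$. Functions in this space are H\"older continuous together with their spatial gradients. On a short time interval the remaining terms therefore have a small Lipschitz constant on bounded sets, and the contraction principle gives a solution.

Multiplying \eqref{ext} by $\hat u$ gives $(\p_t+v\cdot\nabla-\Delta)|u|=0$. Hence $|u|=1$, and \eqref{dir} holds. The solution is smooth for $t>0$ by Proposition \ref{reg}. Continue it to a maximal interval $[0,T)$.

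Since $u_t$ and $v$ vanish on $\p\Omega$, the equations and \eqref{stress} give
\[
\frac d{dt}E(u)=-\|h\|_2^2+\int h\cdot(v\cdot\nabla u),\qquad
\frac12\frac d{dt}\|v\|_2^2=-\nu\|\nabla v\|_2^2-\lambda\int h\cdot(v\cdot\nabla u).
\]
This proves \eqref{EE}. If $T<\infty$ and \eqref{blow} fails, then Lemma \ref{H2} and \eqref{EE} give $\nabla^2u\in L^2(\Omega\times(0,T))$. By Proposition \ref{reg} the solution is smooth up to time $T$ and can be continued, a contradiction.
\end{proof}

\begin{lemma}\label{equi}
For $0\le s<t<T$ and $\varphi\in\mathcal V(\Omega)$, this solution satisfies
\[
\|u(t)-u(s)\|_2^2\le C(t-s),\qquad
\Big|\int(v(t)-v(s))\cdot\varphi\Big|\le C(t-s)\big(\|\nabla\varphi\|_\infty+\|\Delta\varphi\|_2\big).
\]
The constant depends only on $k_1,k_2,k_3,\nu,\lambda$ and an upper bound for $\E(0)$.
\end{lemma}

\begin{proof}
Let $w=u-u(s)$. Since $|w|\le2$,
\[
\frac12\frac d{dt}\|w\|_2^2\le\|w\|_2\|h\|_2+2\|v\|_2\|\nabla u\|_2 .
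\]
Thus $\sup_{[s,t]}\|w\|_2^2\le C(\int_s^t\|h\|_2)^2+C(t-s)\le C(t-s)$, by \eqref{EE}. The second estimate follows on testing \eqref{NS} with $\varphi$, because $v\otimes v$ and $S(u)$ are bounded in $L^1$.
\end{proof}

\section{Arbitrary domains and proofs of Theorems A and B}

\begin{proposition}\label{step}
Let $\Omega$, $u_0$, $v_0$ be as in Theorem \ref{B}. There are $T\in(0,\infty]$ and a weak solution on $[0,T)$ such that, for all $t<T$,
\begin{equation}\label{e1}
\E(t)+\int_0^tD\,ds\le\E(0),\qquad u\in L^2(0,t;H^2_{\rm loc}(\Omega)).
\end{equation}
In the smooth case $u\in L^2(0,t;H^2(\Omega))$. If $T<\infty$, then $(u-u_0,v)$ extends weakly continuously to time $T$ in $H^1_0\times L^2_\sigma$, and
\begin{equation}\label{e2}
\E(T)+\int_0^TD\,ds+\e_*\le\E(0).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Approximation.} Choose $v_{0,n}\in\mathcal V(\Omega)$ converging to $v_0$ in $L^2$. Choose smooth bounded open sets $\Omega_n\Subset\Omega$ which increase to $\Omega$ and contain the supports of $v_{0,n}$. Smooth maps into $S^2$ are dense in $H^1$ in two dimensions \cite{SU}, so there are $u_{0,n}\in C^\infty(\overline{\Omega_n};S^2)$ with $\|u_{0,n}-u_0\|_{H^1(\Omega_n)}\to0$. In the smooth case take instead $\Omega_n=\Omega$, and let $u_{0,n}$ have the same trace as $u_0$.

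Let $(u_n,v_n)$ be the solution on $\Omega_n\times[0,T^n)$ given by Theorem \ref{loc}. Its initial energy tends to $\E(0)$. Extend $(u_n-u_{0,n},v_n)$ by zero to $\Omega$. By \eqref{EE} and Lemma \ref{equi}, these pairs are bounded and weakly equicontinuous in $H^1_0\times L^2_\sigma$ on bounded time intervals. If $T^n<\infty$, extend the pair to later times by its weak limit at $T^n$. The Arzel\`a--Ascoli theorem gives a subsequence and a weakly continuous limit such that
\begin{equation}\label{weak}
(u_n-u_{0,n},v_n)(s_n)\rightharpoonup(u-u_0,v)(s)\quad\text{in }H^1_0\times L^2_\sigma,\qquad\text{whenever }s_n\to s .
\end{equation}
In particular $u_n(s_n)\to u(s)$ in $L^2_{\rm loc}$, $|u|=1$, and $(u,v)(0)=(u_0,v_0)$. The first estimate of Lemma \ref{equi} passes to the limit.

Along this subsequence define
\[
c(t)=\lim_{r\to0}\ \limsup_{n\to\infty}\ \sup\Big\{\int_{\Omega_n\cap B_r(x)}W(u_n(s),\nabla u_n(s)):\ x\in\R^2,\ 0\le s\le t,\ s<T^n\Big\}.
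\]
This function is nondecreasing. Set $T=\inf\{t\ge0:c(t)\ge\e_*\}\in[0,\infty]$.

\emph{Times before $T$.} Let $t<T$. There are $r>0$ and $\e<\e_*$ such that the supremum above is at most $\e$ for all large $n$. By \eqref{blow}, $T^n>t$ for these $n$. The interior case of Lemma \ref{H2} and \eqref{EE} bound $u_n$ in $L^2(0,t;H^2_{\rm loc}(\Omega))$. In the smooth case the domain and boundary values are fixed, so the bound holds in $L^2(0,t;H^2(\Omega))$.

By interpolation, $u_n\to u$ in $L^2(0,t;H^1_{\rm loc})$. For each disc $B$ and $\eta>0$ there are finitely many $e_i\in L^2(B)$ with
\[
\|w\|_{L^2(B)}^2\le\eta\|\nabla w\|_{L^2(B)}^2+\sum_i\Big(\int_Bw\cdot e_i\Big)^2\qquad\text{for all }w\in H^1(B).
\]
Together with \eqref{weak}, this gives $v_n\to v$ in $L^2(0,t;L^2_{\rm loc})$. We can now pass to the limit in every term of the equations. Lower semicontinuity gives \eqref{e1}.

\emph{The time $T$.} Suppose $T<\infty$, allowing for the moment $T=0$. Since $c(T+1/j)\ge\e_*$, there are $n_j\to\infty$, points $x_j$, and times $s_j\le T+1/j$ with $s_j<T^{n_j}$, such that $w_j=u_{n_j}(s_j)$ satisfies
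\[
\int_{\Omega_{n_j}\cap B_{1/j}(x_j)}W(w_j,\nabla w_j)\ge\e_*-1/j .
\]
No subsequence of $s_j$ stays below a time $t<T$, since then $c(t)\ge\e_*$. Hence $s_j\to T$.

Put $O_j=\Omega_{n_j}\setminus B_{1/j}(x_j)$. The removed discs have measure tending to zero. By \eqref{weak}, therefore, $1_{O_j}\nabla w_j\rightharpoonup\nabla u(T)$ and $v_{n_j}(s_j)\rightharpoonup v(T)$ in $L^2(\Omega)$. Along a subsequence $w_j\to u(T)$ almost everywhere. As $W$ is a positive quadratic form in the gradient, with bounded continuous coefficients,
\[
\E(T)\le\liminf_{j\to\infty}\Big(\int_{O_j}W(w_j,\nabla w_j)+\frac1{2\lambda}\|v_{n_j}(s_j)\|_2^2\Big).
\]
Now use \eqref{EE} at time $s_j$, and lower semicontinuity of the dissipation on $[0,t]$ for each $t<T$. This proves \eqref{e2}. For $T=0$ that inequality reads $\E(0)+\e_*\le\E(0)$, so $T>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Apply Proposition \ref{step}. If its time $T$ is finite, call it $T_1$ and apply the proposition again with data $(u(T_1),v(T_1))$. These data have the same boundary values. By \eqref{e2}, at most $\E(0)/\e_*$ such restarts occur. The pieces join weakly continuously, so they form a global weak solution, and \eqref{EI} holds. Proposition \ref{reg} gives the asserted regularity away from the times $T_l$.

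Suppose \eqref{conc} fails at $(x,T_l)$, where $x\in\Omega$. By Lemma \ref{H2} and \eqref{EI}, $\nabla^2u$ is square integrable on $B_r(x)\times(T_l-r,T_l)$ for some $r>0$. By \eqref{e1} the same is true just after $T_l$. Proposition \ref{reg} shows that the point is regular. Conversely, \eqref{conc} cannot hold at a regular point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The preceding proof gives everything except the number of singular points. In the smooth case it also applies to $x\in\p\Omega$, by the boundary cases of Lemma \ref{H2} and Proposition \ref{reg}(i).

Let $\phi\in C_c^\infty(\Omega)$, or $\phi\in C^\infty(\overline\Omega)$ in the smooth case. On $(T_{l-1},T_l)$, where $T_0=0$,
\[
\frac d{dt}\int\phi W=-\int\phi|u_t|^2-\int\p_\alpha\phi\,W_{p_\alpha}\cdot u_t .
\]
The right-hand side is integrable in time. So the measures $W\,dx$ converge, as $t\uparrow T_l$, to a measure $\mu$ of mass at most $E(u(T_{l-1}))$. By lower semicontinuity $\mu\ge W(u(T_l),\nabla u(T_l))\,dx$. By \eqref{conc}, each singular point at time $T_l$ is an atom of mass at least $\e_*$. There are thus at most $(E(u(T_{l-1}))-E(u(T_l)))/\e_*$ such points. Sum over $l$.
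\end{proof}

\section{Regularity at the boundary and proof of Theorem C}

We begin with two estimates for a single map. Let $\HH=\{z=x+iy:y>0\}$. Throughout this section, integrals over discs are taken over their intersections with $\HH$. Let $u:\overline\HH\to S^2$ be smooth, also at infinity in the coordinate $-1/z$, and suppose that
\begin{equation}\label{Lam}
\int_\HH|\nabla u|^2\le\Lambda,\qquad |u_x|+|u_{xx}|\le\frac{\Lambda}{1+x^2}\quad\text{on }\R .
\end{equation}
Constants $C$ may depend on $\Lambda$. Put
\[
\tau=\Delta u+|\nabla u|^2u,\qquad\theta=1+\|\tau\|_{L^2(\HH)},\qquad m(x)=|\nabla u(x,0)|^2 .
\]
Integration by parts gives $\int_\R(|u_y|^2-|u_x|^2)=-2\int_\HH\tau\cdot u_y$, and hence
\begin{equation}\label{poh}
\int_\R m\le C\theta .
\end{equation}

The next lemma bounds $\nabla u$ by its boundary values wherever there is no bubble, even if there are bubbles elsewhere. It combines the classical Bochner formula for $\log|u_z|^2$ with the argument of Brezis and Merle \cite{BM}. Estimates in a similar spirit for almost-harmonic maps of the sphere are due to Topping \cite{T}. We write $\PP$ for the Poisson integral in $\HH$.

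\begin{lemma}\label{obs}
There is an absolute constant $\e\in(0,1)$ with the following property. Let
\[
\RR=\Big\{z=x+iy\in\HH:\int_{B_{y/2}(z)}|\nabla u|^2\le\e\Big\}.
\]
Then
\begin{equation}\label{obs1}
\int_{B_{y/4}(z)}|\nabla u|^2\le Cy^2\big(\PP m(z)+\theta^2\big)\qquad\text{for }z\in\RR .
\end{equation}
Moreover, for all $s\in\R$ and $r>0$,
\begin{equation}\label{obs2}
\int_{\RR\cap B_r(s)}|\nabla u|^2\le Cr\sup_{s'\in\R}\int_{s'-r}^{s'+r}m+Cr^2\theta^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi=u_z=\frac12(u_x-iu_y)$. Let $\nabla_z,\nabla_{\bar z}$ be the covariant derivatives on the complexification of $u^*TS^2$, with Hermitian product $\langle\cdot,\cdot\rangle$. Then $\nabla_{\bar z}\xi=f:=\tau/4$. Put
\[
Q=|\xi|^2+\theta^2/\e,\qquad a=\langle f,\xi\rangle,\qquad b=\langle\xi,\nabla_z\xi\rangle .
\]
We have $\p_{\bar z}Q=a+b$, and
\[
\p_za=\langle\nabla_zf,\xi\rangle+|f|^2,\qquad
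\p_zb=|\nabla_z\xi|^2+\langle\xi,\nabla_zf\rangle+O(|\nabla u|^2|\xi|^2),
\]
where the last term comes from the curvature of $S^2$. Since $|b|^2\le Q|\nabla_z\xi|^2$,
\[
\re\p_z\frac{b-a}Q=\frac{|\nabla_z\xi|^2-|f|^2}{Q}-\frac{|b|^2-|a|^2}{Q^2}+O(|\nabla u|^2)\ge-\frac{|f|^2}Q-C|\nabla u|^2,
\]
with an absolute constant. Also $\frac14\Delta\log Q=\re\p_z\frac{b-a}Q+2\re\p_z\frac aQ$. Consequently
\[
-\Delta\log Q\le\mu+\dv Z,\qquad\mu=C_0\Big(|\nabla u|^2+\e\frac{|\tau|^2}{\theta^2}\Big),\qquad|Z|\le C_0\frac{|\tau|}\theta,
\]
for an absolute $C_0\ge2$. Choose $\e=\pi/(2C_0)$.

Let $w_1$ be the Green potential of $\mu$ in $\HH$. Let $w_2$ solve $-\Delta w_2=\dv Z$ with zero boundary values and $\|\nabla w_2\|_2\le C_0$. Apply the weak maximum principle, after mapping $\HH$ conformally to a disc. It gives $\log Q\le\PP(\log Q)+w_1+w_2$. By Jensen's inequality,
\begin{equation}\label{Qb}
|\nabla u|^2\le4Q\le C(\PP m+\theta^2)\,e^{w_1+w_2}.
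\end{equation}

Fix $z\in\RR$. We claim that the mean of $e^{w_1+w_2}$ over $B_{y/4}(z)$ is at most $C$. The bounds on the mass of $\mu$ and on $\|\nabla w_2\|_2$ are invariant under translation and scaling, so for this claim we may take $z=i$. The Poincar\'e and Trudinger inequalities bound $\int_{B_{1/4}(i)}e^{2w_2}$. For $\zeta\in B_{1/4}(i)$, the formula for the Green function gives
\[
2w_1(\zeta)\le C+\frac1\pi\int_{B_{1/2}(i)}\log\frac4{|\zeta-\zeta'|}\ \mu(\zeta')\,d\zeta' .
\]
The mass of $\mu$ in $B_{1/2}(i)$ is at most $2C_0\e=\pi$. By Jensen's inequality, $e^{2w_1(\zeta)}$ is bounded by $C$ times an average of the functions $|\zeta-\zeta'|^{-1}$, and so has bounded integral. This proves the claim. Now \eqref{obs1} follows from \eqref{Qb} and Harnack's inequality for $\PP m$.

Cover $\RR\cap B_r(s)$ by discs $B_{y_i/4}(z_i)$ with centres in that set, such that the discs $B_{y_i/20}(z_i)$ are disjoint. By \eqref{obs1} and the mean value property,
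\[
\int_{\RR\cap B_r(s)}|\nabla u|^2\le C\int_{B_{2r}(s)}(\PP m+\theta^2).
\]
On each horizontal line, $\PP m$ is an average of translates of $m$. This gives \eqref{obs2}.
\end{proof}

We now estimate the force on the bubbles in the direction of the inner normal. The proof is a Pohozaev identity, with a vector field which is constant on the bubbles, holomorphic away from them, and points into $\HH$ along the boundary.

\begin{lemma}\label{force}
Let $N\ge1$ be an integer and $0<\rho\le\frac12$. Let $\chi\in C^1(\overline\HH;[0,1])$ be supported in $\bigcup_{j=1}^NB_{N\rho}(s_j)$, where $s_j\in\R$. Suppose that $|\nabla\chi|\le N/\rho$ and $\chi=1$ on $\HH\setminus\RR$. Put
\[
M=\theta^2+\frac1\rho\max_{s\in\R}\int_{s-\rho}^{s+\rho}m .
\]
Then, with $C$ depending only on $\Lambda$ and $N$,
\begin{align}
\int_{\{0<\chi<1\}}|\nabla u|^2&\le C\rho^2M,\label{edge}\\
-\int_\HH\chi\,\tau\cdot u_y&\ge\frac{\rho M}8-C\rho\,|\log\rho|\,\theta^2.\label{F}
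\end{align}
\end{lemma}

\begin{proof}
By \eqref{obs2}, $\int_{\RR\cap B_r(s)}|\nabla u|^2\le CMr^2$ for $r\ge\rho$ and $s\in\R$. This gives \eqref{edge}. Let $s_0$ attain the maximum in the definition of $M$, and put $q(z)=\sum_{j=0}^N\rho/(\rho+|z-s_j|)$. Sum over dyadic annuli with radii between $\rho$ and $1$, and use \eqref{Lam} at larger distances. Since $M\ge1$, we obtain
\begin{equation}\label{log}
\int_\RR q^2|\nabla u|^2\le C\rho^2M|\log\rho| .
\end{equation}

For $K\ge2(N+1)^2$, to be chosen, define the holomorphic functions
\[
F(z)=K\sum_{j=0}^N\frac{i\rho}{z-s_j+i\rho},\qquad X=\frac F{1+F}.
\]
Each term of the sum has positive real part on $\overline\HH$. The real part of the $j$th term is at least $(N+1)^{-2}$ on $B_{N\rho}(s_j)\cap\overline\HH$. It follows that
\begin{equation}\label{X}
0\le\re X\le\re F+|F|^2,\qquad|X|\le2Kq,\qquad|1-X|\le\frac{(N+1)^2}K\ \text{ on }\bigcup_{j=0}^NB_{N\rho}(s_j).
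\end{equation}
Set $\tilde X=\chi+(1-\chi)X$. Then $\re\tilde X\ge0$ and $\int_\R\re\tilde X\le C_K\rho$. On $[s_0-\rho,s_0+\rho]$ we have $\re\tilde X\ge\frac12$.

Let $G(x,y)=e^{-y}u_x(x,0)$. By \eqref{Lam}, $G$ is bounded in $L^\infty\cap H^1(\HH)$, and so $\|qG\|_2^2\le C\rho^2|\log\rho|$. With the complex bilinear dot product, define
\[
\Xi=\tilde X\,u_z\cdot u_z-(1-\chi)X\,G\cdot u_z .
\]
On $\R$, the terms of $\re\Xi$ containing $u_x\cdot u_y$ cancel, leaving
\[
\re\Xi=\tfrac14\re\tilde X\,(|u_x|^2-|u_y|^2)-\tfrac12(1-\chi)\re X\,|u_x|^2 .
\]
Stokes' theorem therefore yields
\begin{equation}\label{bd}
\im\int_\HH\p_{\bar z}\Xi=-\frac12\int_\R\re\Xi\ge\frac18\int_\R\re\tilde X\,(m-2|u_x|^2)\ge\frac{\rho(M-\theta^2)}{16}-C_K\rho .
\end{equation}

On the other hand, $\p_{\bar z}(u_z\cdot u_z)=\frac12\tau\cdot u_z$, so
\begin{align*}
\p_{\bar z}\Xi={}&\tfrac12\chi\,\tau\cdot u_z+\chi_{\bar z}\big[(1-X)\,u_z\cdot u_z+X\,G\cdot u_z\big]\\
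&+(1-\chi)X\big[\tfrac12\tau\cdot u_z-G_{\bar z}\cdot u_z-\tfrac14G\cdot\Delta u\big].
\end{align*}
The imaginary part of the first term is $-\frac14\chi\,\tau\cdot u_y$. By \eqref{edge} and \eqref{X}, the second term has $L^1$-norm at most $C\rho M/K+C\rho M^{1/2}$. The third term vanishes outside $\RR$. Since $|\Delta u|\le|\tau|+|\nabla u|^2$, the Cauchy--Schwarz inequality and \eqref{log} bound its $L^1$-norm by
\[
CK\theta\big(\|q\nabla u\|_{L^2(\RR)}+\|qG\|_2\big)\le CK\rho\,\theta\,(M|\log\rho|)^{1/2}.
\]
Combining these bounds with \eqref{bd}, we find
\[
-\int_\HH\chi\,\tau\cdot u_y\ge\Big(\frac14-\frac CK\Big)\rho M-C_K\rho\,\theta^2-C_K\rho\,\theta\,(M|\log\rho|)^{1/2}.
\]
Fix $K$ large and apply Young's inequality to get \eqref{F}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
After a rescaling of time, the equation is $u_t=\Delta u+|\nabla u|^2u$, and $D(t)=\int_\Omega|u_t|^2$ is integrable. Suppose that $(x_0,T)$ is singular, with $x_0\in\p\Omega$. Let $\e$ be the constant of Lemma \ref{obs}.

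\emph{Step 1: reduction to a half-plane.} Choose a small smooth simply connected domain $U\subset\Omega$ which coincides with $\Omega$ near $x_0$. By Theorem \ref{A} we may arrange that $\int_U|\nabla u(T)|^2\le\e/4$, and that $u$ is smooth on $(\overline U\times[T-2\delta,T])\setminus\{(x_0,T)\}$ for some $\delta>0$.

Compose $u$ with a conformal map $\Phi:\HH\to U$ satisfying $\Phi(0)=x_0$, and keep the name $u$. The map $\Phi$ is smooth up to the boundary. With $\sigma=|\Phi'|$, which is positive and bounded, we have
\[
\sigma^2u_t=\tau,\qquad\theta(t)^2\le C(1+D(t)).
\]
The bounds \eqref{Lam} hold uniformly in $t$. For each $r>0$, also uniformly in $t$,
\begin{equation}\label{far}
|\nabla u|\le C_r(1+|z|^2)^{-1}\qquad\text{for }|z|\ge r .
\end{equation}
There is $r_1>0$ such that $u_t=0$ on $(-r_1,r_1)$. We have the pointwise identity
\begin{equation}\label{pt}
\p_t|\nabla u|^2=2\p_\alpha(u_t\cdot\p_\alpha u)-2\sigma^2|u_t|^2 .
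\end{equation}
Hence, for $\phi\in C_c^\infty(B_{r_1}(0);[0,1])$,
\begin{equation}\label{le}
\Big|\frac d{dt}\int_\HH\phi|\nabla u|^2\Big|\le C\big(D+\|\nabla\phi\|_\infty D^{1/2}\big).
\end{equation}

We call $z=x+iy\in\HH$ \emph{charged} at a time $t\in[T-\delta,T)$ if
\[
\int_{B_{3y/4}(z)}|\nabla u(t)|^2\ge\e/2 .
\]
Uncharged points belong to the set $\RR(t)$ which Lemma \ref{obs} associates with $u(t)$.

\emph{Step 2: uncharged points carry little energy.} Let $\beta(r)$ be the supremum of $\int_{B_{y/8}(z)}|\nabla u(t)|^2$ over all uncharged $(z,t)$ with $y\le r$. We claim that
\begin{equation}\label{beta}
\beta(r)\to0\qquad\text{as }r\to0 .
\end{equation}
Let $(z_n,t_n)$ be uncharged with $y_n\to0$. By \eqref{far} we may assume $z_n\to0$. Choose $s_n\in(t_n-y_n^2,t_n)$ with
\[
y_n^2D(s_n)\le\int_{t_n-y_n^2}^{t_n}D\,dt\to0 .
\]
By \eqref{le}, energies localized at scale $y_n$ change by $o(1)$ between $s_n$ and $t_n$. So $z_n\in\RR(s_n)$ for large $n$. By \eqref{obs1} and \eqref{poh}, the energy of $u(s_n)$ in $B_{y_n/4}(z_n)$ is at most $C(y_n\theta(s_n)+y_n^2\theta(s_n)^2)\to0$. A second use of \eqref{le} proves \eqref{beta}.

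\emph{Step 3: the last charged point above a given height.} There are charged points at times arbitrarily close to $T$. Otherwise $\RR(t)=\HH$ for $t$ near $T$. Choose $s_n\uparrow T$ with $(T-s_n)D(s_n)\to0$, and put $r_n=(T-s_n)^{1/2}$. By \eqref{obs2} and \eqref{poh}, $\int_{B_{r_n}(0)}|\nabla u(s_n)|^2\to0$. Then \eqref{le} gives
\[
\sup_{s_n\le t<T}\int_{B_{r_n/2}(0)}|\nabla u(t)|^2\to0,
\]
contrary to \eqref{conc}.

For a large integer $j$, let $t_j$ be the last time at which some point with $y\ge2^{-j}$ is charged. This time exists and is less than $T$. Indeed, charged points lie in a bounded set by \eqref{far}. Moreover $\nabla u(t)\to\nabla u(T)$ in $L^2(\{y>2^{-j-2}\})$, and $\int_\HH|\nabla u(T)|^2\le\e/4$. By the preceding paragraph, the nondecreasing sequence $t_j$ tends to $T$. By continuity in time,
\begin{equation}\label{clear}
\int_{B_{y/8}(z)}|\nabla u(t)|^2\le\beta(y)\qquad\text{for }y\ge2^{-j},\quad t_j\le t<T .
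\end{equation}

Let $z_j$ be charged at time $t_j$, with $y_j\ge2^{-j}$. Then $y_j\to0$, because $t_j\to T$ and each $t_i<T$. Put $\rho_j=2^{2-j}$. If $y_j\ge\rho_j$, then $B_{3y_j/4}(z_j)$ is covered by a bounded number of discs from \eqref{clear}, and $\e/2\le C\beta(2y_j)$. By \eqref{beta} this is impossible for large $j$. Thus
\begin{equation}\label{height}
\rho_j/4\le y_j<\rho_j\qquad\text{for large }j .
\end{equation}

\emph{Step 4: the first moment of the bubbles.} Fix a large $j$ and write $\rho=\rho_j$. Choose the following smooth functions with values in $[0,1]$, independent of $j$:
\begin{itemize}
\item $\eta$ equals $1$ on $B_6$ and is supported in $B_7$;
\item $\Theta$ vanishes on $[0,\e/4]$ and equals $1$ on $[\e/2,\infty)$;
\item $\vartheta$ equals $1$ on $[0,2]$ and vanishes on $[3,\infty)$.
\end{itemize}
Define
\[
\chi(x,y,t)=\vartheta\Big(\frac y\rho\Big)\,\Theta\Big(\int_\HH\eta\Big(\frac{\zeta-x}\rho\Big)|\nabla u(\zeta,t)|^2\,d\zeta\Big),\qquad
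Y_j(t)=\frac1\rho\int_\HH\sigma^2y\,\chi\,|\nabla u|^2 .
\]
Let $t_j<t<T$. If $\chi(z,t)<1$, then $z$ is uncharged. For $y\ge2^{-j}$ this follows from the definition of $t_j$. For smaller $y$ it follows from the definition of $\Theta$, since $B_{3y/4}(z)\subset B_{6\rho}(x)$.

The energy bound shows that $|\nabla\chi|\le C/\rho$, and that $\chi$ is supported in a bounded number of discs of radius $C\rho$ centred on $\R$. So Lemma \ref{force} applies, with $N$ independent of $j$ and $t$. For large $j$, \eqref{far} places the support of $\chi$ in $B_{r_1/2}(0)$, and \eqref{le} gives $|\chi_t|\le C(D+D^{1/2}/\rho)$.

By \eqref{pt},
\[
\rho Y_j'=-2\int\chi\,\tau\cdot u_y-2\int\sigma^4y\chi|u_t|^2-2\int y\,\p_\alpha(\sigma^2\chi)\,u_t\cdot\p_\alpha u+\int\sigma^2y\,\chi_t|\nabla u|^2 .
\]
We have $y\le3\rho$ on the support of $\chi$, and the derivatives of $\chi$ vanish outside $\{0<\chi<1\}$. By \eqref{edge}, the energy in that set is at most $C\min\{1,\rho^2M\}$. The last three terms are therefore bounded in absolute value by $C\rho\,(D+D^{1/2}+(DM)^{1/2})$. Using \eqref{F} for the first term, we obtain
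\begin{equation}\label{ode}
Y_j'\ge\frac M4-C(DM)^{1/2}-C|\log\rho_j|\,(1+D)\ge-Cj\,(1+D)\qquad\text{on }(t_j,T).
\end{equation}

\emph{Step 5: conclusion.} By \eqref{height}, at time $t_j$ we have $\chi=1$ and $y\ge\rho_j/16$ on $B_{3y_j/4}(z_j)$. Hence $Y_j(t_j)\ge c_0$, with $c_0>0$ independent of $j$.

Let $\ell\ge1$ be an integer. At time $t_{j+\ell}$, the region $\{y<2^{-j-\ell}\}$ contributes at most $C2^{-\ell}$ to $Y_j$. The rest of the support of $\chi$ is covered by at most $C_\ell$ discs to which \eqref{clear} applies, with $j+\ell$ in place of $j$. Thus
\[
Y_j(t_{j+\ell})\le C2^{-\ell}+C_\ell\,\beta(3\rho_j).
\]
Fix $\ell$ so large that the first term is at most $c_0/4$. By \eqref{beta}, $Y_j(t_{j+\ell})\le c_0/2$ for all large $j$. Integrating \eqref{ode} gives
\[
\int_{t_j}^{t_{j+\ell}}(1+D)\,dt\ge\frac cj\qquad\text{for all large }j .
\]
Each time lies in at most $\ell$ of the intervals $(t_j,t_{j+\ell})$. Summing over $j$ gives $\int_{T-\delta}^T(1+D)\,dt=\infty$, a contradiction.
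\end{proof}

\begin{remark}
Step 4 uses the fact that the energy flux $u_t\cdot W_{p_\alpha}$ is a multiple of $u_t\cdot\p_\alpha u$, which is the density of the force. This fails for unequal constants. With a fluid, the flux also contains the transport term $Wv$.
\end{remark}

\section{Appendix: regularity of solutions with square integrable second derivatives}

Let $O\subset\R^2$ be smooth and bounded, let $I$ be a bounded interval, and let $1<p<\infty$. We use two linear results. In both, the bound for the inverse stays finite as $I$ shrinks.
\begin{itemize}
\item \cite{DK} Let $a^{\alpha\beta}(x,t)$ be bounded and uniformly elliptic. Suppose that their mean oscillation in $x$ over discs of radius $r$ tends to zero uniformly as $r\to0$. Then $\p_t-a^{\alpha\beta}\p_{\alpha\beta}$, with zero initial and Dirichlet data, is an isomorphism from $W^{2,1}_p(O\times I)$ onto $L^p(O\times I)$.
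\item \cite{GS} The Stokes system with zero initial and Dirichlet data has a unique solution in $W^{2,1}_p(O\times I)$ for each right-hand side in $L^p(O\times I)$.
\end{itemize}
For $1<p<4$ and $w$ vanishing at the initial time, the parabolic Sobolev inequality gives
\begin{equation}\label{pert}
\|b^\alpha\p_\alpha w\|_{L^p}\le C\|b\|_{L^4}\|w\|_{W^{2,1}_p}.
\end{equation}
By a Neumann series, both isomorphisms therefore persist on short intervals after adding a first-order term with coefficients in $L^4$.

\begin{proposition}\label{reg}
Let $(u,v)$ be a weak solution on $O\times(t_1,t_2)$, where $O$ is a bounded open set, and assume that
\[
\nabla u,\ v\in L^\infty(t_1,t_2;L^2(O))\cap L^2(t_1,t_2;H^1(O)).
\]
\begin{itemize}
\item[(i)] In the case of \eqref{GF}, $u$ is smooth in $O\times(t_1,t_2]$. It is smooth up to any smooth open part of $\p O$ on which it has smooth time-independent boundary values.
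\item[(ii)] In the case of \eqref{NS}--\eqref{dir}, with $v$ weakly continuous in $L^2_{\rm loc}(O)$, every point of $O\times(t_1,t_2)$ is regular.
\item[(iii)] If in \textup{(ii)} $O$ is smooth, $v=0$ on $\p O$, and $u$ has smooth time-independent boundary values, then $(u,v)$ is smooth on $\overline O\times(t_1,t_2]$.
\end{itemize}
\end{proposition}

\begin{proof}
All statements below are local in time and space, and hold up to the boundary where the hypotheses allow.

\emph{The director.} Ladyzhenskaya's inequality gives $\nabla u,v\in L^4$. By \eqref{ell},
\[
u_t-a^{\alpha\beta}(u)\p_{\alpha\beta}u=b^\alpha\p_\alpha u,\qquad|b|\le C(|\nabla u|+|v|)\in L^4 .
\]
So $u\in W^{2,1}_2$, and $u$ is continuous in time with values in $H^1$. By Poincar\'e's inequality, the coefficients $a^{\alpha\beta}(u)$ have uniformly vanishing mean oscillation in $x$.

Let $g$ be a smooth extension of the boundary values, with $g=0$ in the interior case. Let $\phi$ be a space-time cut-off on a short time interval, vanishing initially. Then $w=\phi(u-g)$ has zero initial and Dirichlet data on a smooth subdomain, and
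\[
w_t-a^{\alpha\beta}(u)\p_{\alpha\beta}w-b^\alpha\p_\alpha w\in L^4 .
\]
Use solvability in $W^{2,1}_p$ and uniqueness in $W^{2,1}_2$. We obtain $u\in W^{2,1}_p$ for all $p<4$. Hence $\nabla u\in L^q$ for all $q<\infty$, and $\dv S(u)\in L^p$ for all $p<4$. For \eqref{GF} it follows that $u\in W^{2,1}_q$ for all $q<\infty$, and Schauder theory proves (i).

\emph{The velocity up to the boundary.} In case (iii), $v\cdot\nabla v\in L^{4/3}$, so $v\in W^{2,1}_{4/3}$ away from $t_1$. Multiply $v$ by a cut-off in time and treat $v\cdot\nabla$ as a first-order term. By \eqref{pert} and the Stokes estimate, $v\in W^{2,1}_p$ for all $p<4$. Thus $v,\nabla v\in L^q$ for all $q<\infty$. The two linear estimates now give $u,v\in W^{2,1}_q$ for all $q<\infty$. The equations are then subcritical, and the usual bootstrap proves (iii).

\emph{The velocity in the interior.} In case (ii), the vorticity $\omega=\p_1v^2-\p_2v^1\in L^2$ satisfies
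\[
\omega_t-\nu\Delta\omega+\dv(v\omega)=\dv F,\qquad F=\lambda(-(\dv S)_2,(\dv S)_1).
\]
For an interior cut-off $\phi$, the function $\phi\omega$ satisfies the same equation with right-hand side
\[
\dv(\phi F-2\nu\omega\nabla\phi)+\omega(\phi_t+\nu\Delta\phi+v\cdot\nabla\phi)-F\cdot\nabla\phi .
\]
On $\R^2\times I$, the operators $(\p_t-\nu\Delta)^{-1}\dv$ and $(\p_t-\nu\Delta)^{-1}$ map $L^p$ to $L^q$, for $1<p\le q<\infty$, when $\frac1p-\frac1q\le\frac14$ and $\frac1p-\frac1q\le\frac12$, respectively. In particular, after restricting $v$ to the support of $\phi$, the map $w\mapsto(\p_t-\nu\Delta)^{-1}\dv(vw)$ has small norm on $L^q$, for $2\le q<\infty$ and short intervals.

Starting from $\omega\in L^2$, we thus get $\omega\in L^4_{\rm loc}$. Repeating the argument gives $\omega\in L^q_{\rm loc}$ for every $q<\infty$. Since $\dv v=0$ and $v\in L^\infty_tL^2_x$, interior elliptic estimates give $v,\nabla v\in L^q_{\rm loc}$.

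Suppose now that the spatial derivatives of $u$ and $v$ up to order $j\ge1$ lie in every $L^q_{\rm loc}$ with $q<\infty$. The director equation, differentiated $j-1$ times, gives the same for $\nabla^{j+1}u$. The vorticity equation then gives it for $\nabla^j\omega$, and hence for $\nabla^{j+1}v$. By induction and the equations, all spatial derivatives of $u$, $\omega$, $u_t$ and $\omega_t$ lie in every such space. So all spatial derivatives of $u$ and $\omega$ are continuous.

Finally, $v(t)$ is locally bounded in every $C^j$ norm, locally uniformly in $t$, and it is weakly continuous in $t$. Its spatial derivatives are therefore continuous as well. This proves (ii).
\end{proof}

\end{document}
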